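\documentclass[12pt,letterpaper]{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}

\theoremstyle{remark}
\newtheorem{rema}[theorem]{Remark}
\newtheorem{exem}[theorem]{Example}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\CS}{\mathrm{CS}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\LL}{\mathbf{L}}

\title[Second-order equations and natural boundaries]{Second-order equations, natural boundaries and curves of poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a solution of an algebraic differential equation of the second order cannot have a natural boundary in the domain where the coefficients of the equation are meromorphic. The equation may be non-autonomous and of any degree, and nothing is assumed about its other solutions. More generally, a single-valued solution has only countably many singular points. The movable ones are isolated, and occur only if the equation splits into two equations of the first order. All of this fails in order three. The proofs use the affine structures carried by the curves of poles of the equation, a tool introduced by Guillot and Rebelo for vector fields on surfaces.\\

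\noindent\textsc{R\'esum\'e}. Nous montrons qu'une solution d'une \'equation diff\'erentielle alg\'ebrique du second ordre, autonome ou non, n'a pas de fronti\`ere naturelle dans le domaine o\`u les coefficients sont m\'eromorphes. Plus g\'en\'eralement, les points singuliers d'une solution uniforme forment un ensemble d\'enombrable. Ceux qui sont mobiles sont isol\'es et n'existent que si l'\'equation se ram\`ene \`a deux \'equations du premier ordre.
\end{abstract}

\maketitle

\section{Introduction}

In his Stockholm lectures~\cite{painleve}, Painlev\'e described the singularities of the solutions of the algebraic differential equations of the first order,
$$G(t,w,w')=0.$$
Away from a discrete set of values of~$t$, which can be read from the equation, a solution has only poles and algebraic branch points. Nothing of the kind holds in order three. The series $\sum_{n\in\mathbf{Z}} t^{n^2}$ cannot be continued beyond the unit disk and, as Jacobi found~\cite{jacobi}, it satisfies an algebraic equation of the third order. Such equations are also satisfied by the automorphic functions of Kleinian groups, whose singular sets may be circles, Cantor sets or non-rectifiable curves (see~\cite{chazy}, \cite{guillot-halphen}).

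Between these two cases lie the equations
\begin{equation}\label{eq}F(t,w,w',w'')=0,\end{equation}
where $F$ is a non-zero polynomial in $w,w',w''$ whose coefficients are meromorphic functions of~$t$ in a domain $B\subset\mathbf{C}$. Their solutions may have movable essential singularities. For instance, $\exp(1/(t-c))$ solves
\begin{equation}\label{essential}(ww''-w'^2)^2+4ww'^3=0\end{equation}
for every~$c$. They may also have points of accumulation of algebraic branch points, as Smith showed~\cite{smith}. This leaves the following question: \emph{Can a solution of an algebraic equation of the second order have a natural boundary?}

To our knowledge, the answer was known only for special equations. Those of the first degree whose general solution is single-valued were listed by Painlev\'e and Gambier~\cite{gambier}, and their solutions have no natural boundaries. For some other families, the singularities reached along paths of finite length are algebraic (see~\cite{filipuk-halburd} and its references). The strongest results concern \emph{autonomous} equations, that is, meromorphic vector fields on surfaces. Guillot and Rebelo~\cite{guillot-rebelo} proved that if all the solutions are single-valued, each one is defined in the complement of a countable set. Guillot~\cite{guillot-single} later obtained the same conclusion for an individual single-valued solution. These theorems do not apply to~(\ref{eq}), which is a vector field in dimension three, the dimension in which natural boundaries do occur.\\

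We answer the question in the negative for all the equations~(\ref{eq}).

\begin{theorema}
Let $w$ be a meromorphic function on the unit disk~$\mathbf{D}$ and let $B$ be a disk centered at a point of~$\partial\mathbf{D}$. If $w$ satisfies on $B\cap\mathbf{D}$ an equation~(\ref{eq}) with coefficients meromorphic in~$B$, then $w$ extends meromorphically across a dense open subset of the arc $B\cap\partial\mathbf{D}$.
\end{theorema}

There is no hypothesis on the degree of~$F$, on the growth of~$w$ or on the other solutions. Thus three is the lowest order in which a natural boundary can appear.

Theorem~A is a case of a result that also excludes Cantor sets. Let $w$ be meromorphic on a non-empty open set $\Omega\subset B$. We say that $w$ is \emph{single-valued in~$B$} if every path in~$B$ along which one of its germs can be meromorphically continued is contained in~$\Omega$. The points of $B\cap\partial\Omega$ are then the \emph{singular points} of~$w$; poles are not among them. A singular point is \emph{isolated} if $\Omega$ contains a punctured neighborhood of it.

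\begin{theoremb}
For every equation~(\ref{eq}) there is a countable set $\Theta\subset B$ such that, for every solution that is single-valued in~$B$, the singular points outside~$\Theta$ are isolated. In particular, such a solution is defined in the complement of a countable subset of~$B$.
\end{theoremb}

Equation~(\ref{essential}) has movable isolated singularities, and it is of a particular kind: the function $u=w'/w$ satisfies $u'^2+4u^3=0$. This is the only way in which they can arise. Let $\kk$ be the algebraic closure of the field of meromorphic functions on~$B$.

\begin{theoremc}
Suppose that $F$ involves $w''$ and is irreducible over~$\kk$. The set~$\Theta$ may be chosen with the following property. If one single-valued solution has a singular point outside~$\Theta$, then there is a non-constant rational function $u(w,w',w'')$ on the surface $\{F=0\}$ over~$\kk$ which, by virtue of~(\ref{eq}), satisfies an algebraic equation of the first order with coefficients in~$\kk$.
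\end{theoremc}

Our starting point is the idea, due to Guillot and Rebelo~\cite{guillot-rebelo}, that single-valuedness can be read on the invariant curves of zeros and poles of a vector field, through the affine structures that they inherit. We follow the form that it takes in Guillot's study of vector fields without separatrices~\cite{guillot-kato}, where the ramification indices orient the dual graph of an invariant divisor and determine its shape. As in~\cite{guillot-single}, we apply it only to the curves on which one given solution accumulates. We find that they support a nef divisor of vanishing self-intersection. For autonomous equations such a divisor leads to a fibration. For~(\ref{eq}) it need not, as the six equations of Painlev\'e show. Our second step is to prove that, when there is no fibration, the divisor cannot be reached in finite time.\\

Section~\ref{sec-gen} sets up the geometry, reduces the singularities of the equation and introduces the affine structures. Section~\ref{sec-curves} describes the curves approached by a single-valued solution, and Section~\ref{sec-rigid} deals with the case where there is no fibration. Theorems~B and~C are proved in Section~\ref{sec-movable}. Section~\ref{sec-boundaries} contains the proof of Theorem~A and some of its consequences. We use freely the intersection theory of projective surfaces, as found in~\cite{BPV}.

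\section{Generalities}\label{sec-gen}

\subsection{Equations and vector fields}\label{ss-models}

Let $\LL$ be the function field of an irreducible surface over~$\kk$ and let $X$ be a derivation of~$\LL$ that extends~$d/dt$. If $F$ is irreducible over~$\kk$ and involves~$w''$, the function field of $\{F=0\}$ has a unique such derivation with $Xw=w'$ and $Xw'=w''$. A \emph{model} is a smooth projective surface~$S$ over~$\kk$ with function field~$\LL$. If $x,y$ are local parameters at a point of~$S$, and $\partial_t$ is the extension of~$d/dt$ that annihilates them, then
$$X=\partial_t+(Xx)\partial_x+(Xy)\partial_y.$$

Let $Y=\sum a_EE$ be the divisor of poles of~$X$. If $s$ is a local equation of~$Y$, the derivation $Z=sX$ is regular, and $Zt=s$, $Zx$ and $Zy$ have no common factor. A curve $\{x=0\}$ is \emph{invariant} if $x$ divides~$Zx$, and \emph{transverse} otherwise. A point~$p$ is \emph{singular} if $s$, $Zx$ and $Zy$ vanish at~$p$, and \emph{regular} otherwise. There are finitely many singular points. At each of them, $Z$ induces a $\kk$-linear endomorphism of $\mathfrak{m}_p/\mathfrak{m}_p^2$, its \emph{linear part}.

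Any finite collection of objects over~$\kk$ is defined over the field of meromorphic functions of a finite branched covering of~$B$. Let $t_0$ avoid a suitable discrete subset of~$B$, let $\Delta$ be a small disk centered at~$t_0$, and choose a sheet of the covering over~$\Delta$. The model becomes a smooth projective family of complex surfaces $t:M\to\Delta$, and $X$ becomes a meromorphic vector field on~$M$ with $Xt=1$. The given curves and points become families of curves and sections, which we denote by the same letters. In the fiber~$S_0$ over~$t_0$, they have the same incidences, intersection numbers and orders of vanishing as in~$S$.

We call $t_0$ \emph{general} if, moreover, the ratio of the eigenvalues at a singular point is not rational at~$t_0$ unless it is constant. The points that are not general form a countable set. Whenever we fix finitely many further objects over~$\kk$, we enlarge this set accordingly.

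\subsection{Reduction of the singularities}

\begin{defi}\label{def-reduced}
A model is \emph{reduced} if the support of~$Y$ has simple normal crossings and if, at every singular point, the branches of~$Y$ are invariant, the linear part is not nilpotent and the ratio of its eigenvalues is not a positive rational. It is \emph{minimal} if it has the least Picard number among reduced models. A singular point of a reduced model is a \emph{corner} if it lies on two components of~$Y$, and is \emph{free} otherwise.
\end{defi}

The next result is a variant of Seidenberg's theorem~\cite{seidenberg}; compare with the three-dimensional reduction of~\cite{mcquillan-panazzolo}. Since the centers of the blowups move with~$t$, we give a proof.

\begin{prop}\label{reduction}
Reduced models exist.
\end{prop}

\begin{proof}
Start with a model in which the support of~$Y$ is contained in a divisor~$D$ with simple normal crossings, and add to~$D$ every exceptional curve created below. For a component~$E$ of~$D$, put $\ell_E=a_E$ if $E$ is invariant and $\ell_E=a_E+1$ if it is not. This is the least $\ell\geq0$ for which $x^\ell X$ is regular and tangent to $E=\{x=0\}$ at its generic point. Let $\tilde s$ be a local equation of $\sum\ell_EE$ and $\tilde Z=\tilde sX$. We declare some points~$p$ of the support of~$Y$ to be \emph{bad}, and give them a height $h(p)\geq2$.
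\begin{itemize}
\item At a node of~$D$, write $\tilde Z=\tilde s\partial_t+\alpha x\partial_x+\beta y\partial_y$. The generators of the ideal $J=(\alpha,\beta,\tilde s)$ have no common factor. Let $r$ be its order. The point is bad if $r\geq1$, and $h=r+1$.
\item At a smooth point of~$D$, write $\tilde Z=x^\ell\partial_t+\alpha x\partial_x+\beta\partial_y$. If $\{x=0\}$ is invariant, let $h=\ord\beta(0,y)$; the point is bad if $\alpha(p)=0$ and $h\geq2$. If it is transverse, then $x$ divides~$\beta$, and we let $h=1+\ord\alpha(0,y)$; the point is bad if it is singular.
\end{itemize}
There are finitely many bad points. A point of~$Y$ that is not bad is either regular, or has invariant branches and a non-nilpotent linear part. Blow up a bad point~$p$, and let $p'$ be a bad point of the exceptional curve~$E'$. We claim that $h(p')\leq h(p)$.

Let $p$ be a node. At the two nodes on~$E'$, the ideal~$J$ is the weak transform of the one at~$p$, and has order at most~$r$. In the chart $y=xy'$, the new~$\tilde Z$ is
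$$x^{-r}\big(\tilde s\partial_t+\alpha x\partial_x+(\beta-\alpha)y'\partial_{y'}\big).$$
Suppose that $p'$ is not a node, so that $E'$ is a curve of poles. If the homogeneous parts of degree~$r$ of $\alpha$ and~$\beta$ differ, then $E'$ is invariant and $h(p')\leq r$. If they agree, then $E'$ is transverse and $h(p')\leq r+1$.

Let $p$ be a smooth point of~$D$, and put $\rho=\min(\ord\beta,\,1+\ord\alpha,\,1+\ell)$. Then $1\leq\rho\leq h(p)$ and $\ell_{E'}=\ell-\rho+1$. In the chart $y=xy'$, the coefficients of $x\partial_x$ and~$\partial_{y'}$ in the new~$\tilde Z$ are $\alpha/x^{\rho-1}$ and $(\beta-y\alpha)/x^\rho$. On~$E'$ they are polynomials in~$y'$ of degrees at most $\rho-1$ and~$\rho$, so $h(p')\leq\rho$ in this chart. The remaining point of~$E'$ is a node. In the chart $x=uy$, the coefficients of $u\partial_u$ and $y\partial_y$ are
$$A_1=(y\alpha-\beta)/y^\rho,\qquad A_2=\beta/y^\rho.$$
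One of them vanishes to order $h(p)-\rho$ on $\{u=0\}$, so $h(p')\leq h(p)-\rho+1$ at the node. The claim follows.

If blowing up bad points never ends, there is an infinite sequence of them, each lying on the exceptional curve of the previous one. We may assume that $h$ is constant along it. Its points are not eventually all nodes, because successive weak transforms of an $\mathfrak{m}$-primary ideal end up being trivial. They are not eventually all smooth points of~$D$, because then $\rho=h\geq2$ and $\ell$ would decrease at every step. So some smooth point~$p$ is followed by a node, and $\rho=1$ at~$p$. As $p$ is bad, this means that the linear term of~$\beta$ is $cx$, with $c\neq0$. At the node we then have
\begin{equation}\label{nilpotent}(A_1,A_2)|_{y=0}=(-jcu,\,cu)\end{equation}
with $j=1$.

Consider any bad node satisfying~(\ref{nilpotent}) for some $j\geq1$. It has $r=1$, and the linear parts of $A_1$ and~$A_2$ differ. After blowing it up, the bad points of the new curve are therefore nodes. The node on the transform of $\{y=0\}$ is not bad, since $A_2/u$ is a unit there. The other one, if bad, satisfies~(\ref{nilpotent}) with $j+1$ in place of~$j$. Hence all the following points of the sequence are nodes, a contradiction.

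We have reached a model without bad points. It remains to remove the singular points whose eigenvalues $\lambda,\mu$ have a positive rational ratio. If $\lambda\neq\mu$, a blowup replaces such a point by two, with eigenvalues $(\lambda,\mu-\lambda)$ and $(\lambda-\mu,\mu)$. If $\lambda=\mu$, it yields either a transverse curve of regular points, or an invariant curve with a single singular point, of eigenvalues $(\lambda,0)$. Euclid's algorithm concludes the proof.
\end{proof}

From now on, $S$ is a minimal model and $t_0$ is general.

\subsection{The affine structure of a curve of poles}\label{ss-affine}

Let $E\subset S_0$ be an invariant component of~$Y$, and $a=a_E$. Let $x$ be a rational function with a simple zero along~$E$. Then $x^aX$ induces a non-zero rational vector field on~$E$. Let $\sigma$ be the dual one-form, and put $\vartheta=(x^{a-1}Xx)|_E\,\sigma$. If $x$ is replaced by~$gx$, these forms become $g^{-a}\sigma$ and $\vartheta+dg/g$. Hence the multivalued function
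$$\xi=\int\exp\Big(a\int\vartheta\Big)\,\sigma$$
is well defined up to affine maps, and gives~$E$ an affine structure with singularities. This is the structure of \cite[Prop.~8]{guillot-rebelo}; the term~$\partial_t$ of~$X$ does not affect its definition.

For $p\in E$, take $x$ to be a local equation of~$E$ at~$p$ and set
$$\CS(E,p)=\Res_p\vartheta,\qquad\theta(E,p)=1+\ord_p\sigma+a\Res_p\vartheta.$$
The first number is the Camacho--Sad index~\cite{camacho-sad}. The second is the inverse of the ramification index of~\cite{guillot-rebelo}. By the residue theorem,
\begin{equation}\label{indices}\sum_{p\in E}\CS(E,p)=E^2,\qquad\sum_{p\in E}\big(1-\theta(E,p)\big)=\chi(E),\end{equation}
where $\chi(E)$ is the topological Euler characteristic.

Table~\ref{table} gives these invariants at the points of $E=\{x=0\}$. At a singular point, $\mu$ is the eigenvalue along~$E$ and $\lambda$ is the other one. The last two lines assume that $\mu\neq0$. If $\mu=0$, then $\lambda\neq0$ and $\vartheta$ has a multiple pole.

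\begin{table}[ht]
\small
\begin{tabular}{|l|l|c|c|}\hline
point & $Z$ & $\theta$ & $\CS$\\ \hline\hline
regular & $x^a\partial_t+\alpha x\partial_x+\beta\partial_y$ & $1$ & $0$\\ \hline
transverse crossing & $x^ay^b\partial_t+\alpha x\partial_x+\beta\partial_y$ & $b+1$ & $0$\\ \hline
free & $x^a\partial_t+\alpha x\partial_x+(\mu y+cx+\cdots)\partial_y$ & $a\lambda/\mu$ & $\lambda/\mu$\\ \hline
corner & $x^ay^b\partial_t+\alpha x\partial_x+\beta y\partial_y$ & $b+a\lambda/\mu$ & $\lambda/\mu$\\ \hline
\end{tabular}
\medskip
\caption{Local forms along an invariant curve of poles. Here $a,b\geq1$. In the first two lines, $\beta(p)\neq0$. In the last two, $\alpha(p)=\lambda$, and in the last one, $\beta(p)=\mu$.}\label{table}
\end{table}

We will use the description of the uniformizable affine structures on a punctured disk \cite[Prop.~6]{guillot-rebelo} (see also \cite[\S2]{guillot-single}), in the following form.

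\begin{prop}[Guillot--Rebelo]\label{uniformizable}
Suppose that, in a punctured neighborhood of~$p$, every path along which $\xi$ returns to its initial value is closed. Then $\vartheta$ has at most a simple pole at~$p$, and $\theta(E,p)$ is either zero or the inverse of an integer.
\end{prop}

\subsection{Single-valued solutions}\label{ss-solutions}

A \emph{solution} is a holomorphic section $\phi:\Omega\to M$ over an open set $\Omega\subset\Delta$ such that its image~$\Gamma$ has no component contained in~$Y$, and is tangent to~$X$ off~$Y$. It is \emph{single-valued} if every path in~$\Delta$ along which one of its germs can be continued lies in~$\Omega$. We do not require $\Omega$ to be connected.

Until the end of Section~\ref{sec-rigid}, $\phi$ is a single-valued solution and $t_0\in\partial\Omega$. The vector fields~$Z$ define a foliation by curves on the regular part of~$M$.

\begin{lemma}\label{leaves}
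A leaf that meets~$\Gamma$ is contained in~$\Gamma$. In particular, $t$ is injective on it.
\end{lemma}

\begin{proof}
The function~$t$ is not constant on the leaf. The complement of its critical points is connected, and the paths in this complement give continuations of~$\phi$. So the complement lies in~$\Gamma$. As $t$ is injective there, it has no critical points.
\end{proof}

\begin{lemma}\label{limitset}
The limit set $\Lambda=\overline\Gamma\cap S_0$ is a non-empty union of invariant components of~$Y$.
\end{lemma}

\begin{proof}
It is non-empty since $t:M\to\Delta$ is proper. Let $p\in\Lambda$ be regular. If $t$ were not constant on the leaf through~$p$, it would take the value~$t_0$ on every nearby plaque, and Lemma~\ref{leaves} would give $t_0\in\Omega$. So $Zt=0$ along this leaf, which is then the regular part of an invariant component of~$Y$ in~$S_0$. By Lemma~\ref{leaves}, $\overline\Gamma$ is saturated, so this component lies in~$\Lambda$. The same argument shows that the limit values of~$\phi$ at any point of $\Delta\cap\partial\Omega$ belong to~$Y$.

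It remains to see that $\Lambda$ has no isolated point. Suppose that $p$ is one, and take coordinates $(t,x,y)$ at~$p$. There are a bidisk~$Q$ and a disk $\Delta'\ni t_0$ such that $\Gamma$ does not meet $\Delta'\times\partial Q$. The set $\Omega'$ of the $t\in\Omega$ with $\phi(t)\in\Delta'\times Q$ is open and closed in $\Omega\cap\Delta'$. The holomorphic function $s\circ\phi$ on~$\Omega'$ is not identically zero, and tends to zero at every point of $\Delta'\cap\partial\Omega'$. By Rad\'o's theorem, its extension by zero is holomorphic on~$\Delta'$, so $\Delta'\setminus\Omega'$ is discrete. The bounded functions $x\circ\phi$ and $y\circ\phi$ then extend across~$t_0$, a contradiction.
\end{proof}

\section{Curves of poles approached by a single-valued solution}\label{sec-curves}

The connected components of~$Y$ that meet~$\Lambda$ are of a very restricted kind.

\begin{prop}\label{structure}
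Let $Y_0$ be a connected component of~$Y$, taken with its multiplicities, that meets~$\Lambda$. Then:
\begin{enumerate}
\item Every irreducible component of~$Y_0$ is invariant, and the restriction of~$Z$ to it has only simple zeros.
\item There is a $\mathbf{Q}$-divisor $P\leq Y_0$, effective and with the same support as~$Y_0$, such that $P\cdot E=0$ for every component~$E$ of~$Y_0$. We have $K_S\cdot P\leq0$, with equality only if $Y_0$ has no free singular points.
\item The components on which $P$ and $Y_0$ have different coefficients form disjoint chains $E_1,\ldots,E_r$ of rational curves with $E_i^2\leq-2$. Each chain meets the rest of~$Y_0$ at a single point, which lies on~$E_1$.
\end{enumerate}
\end{prop}

We begin with the local situation.

\begin{lemma}\label{local}
Let $E\subset\Lambda$ be a component of~$Y$.
\begin{enumerate}
\item At each $p\in E$, $\theta(E,p)$ is zero or the inverse of an integer.
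\item The curve~$E$ meets no transverse component of~$Y$, and $\mu\neq0$ at each of its singular points. At a free one, $\theta(E,p)\leq0$.
\item At a corner of~$E$, $\lambda/\mu$ is a negative rational, and the other branch lies in~$\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take coordinates $(t,x,y)$ at~$p$ with $E=\{x=0\}$. Let $c$ be a path in a small punctured disk of the $y$-axis along which $\xi$ returns to its initial value. There are points $(t_n,x_n,c(0))$ of~$\Gamma$ with $t_n\to t_0$ and $0\neq x_n\to0$. Follow their leaves over~$c$, using $y$ as a parameter. We rescale as in Painlev\'e's $\alpha$-method. Uniformly near~$c$, the functions $x/x_n$ converge to $\exp\int\vartheta$, and the functions $(t-t_n)/x_n^a$ converge to a determination of~$\xi$ that vanishes at both ends of~$c$. By Hurwitz's theorem, $t$ takes the value~$t_n$ again at a point of the leaf whose $y$-coordinate tends to~$c(1)$. By Lemma~\ref{leaves}, this is the initial point. So $c$ is closed, and Proposition~\ref{uniformizable} applies.

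This gives~(1) and, by Table~\ref{table}, the first sentence of~(2). At a singular point, $\lambda/\mu$ is rational at~$t_0$, hence constant, hence not positive. This completes~(2).

Let $p$ be a corner. With $\tau=\log y$ as a parameter, the leaves satisfy
$$\frac{d\log x}{d\tau}=\frac\alpha\beta,\qquad\frac{dt}{d\tau}=\frac{x^ay^b}{\beta}.$$
Fix a small $\delta>0$ and points $(t_n,x_n,\delta)\in\Gamma$ with $t_n\to t_0$ and $0\neq x_n\to0$. We follow their leaves as $\tau=\log\delta-v$, for real $v\geq0$.

Suppose that $\lambda=0$. Since $Z$ does not vanish identically on $\{y=0\}$, we have $\alpha/\beta=x^kg(t,x)+O(y)$, with $k\geq1$ and $g(t_0,0)\neq0$. Stop when $y=|x_n|^{k+1}$. This takes a time $v=O(\log(1/|x_n|))$, during which $|\alpha/\beta|=O(|x|+|y|)$. So $|x|$ stays comparable to~$|x_n|$, and $t$ changes by~$O(|x_n|^a)$. Let $(t^*,x^*,y^*)$ be the point reached and $\tau^*=\log y^*$. For $\tau=\tau^*+z$, locally uniformly in $z\in\mathbf{C}$,
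$$\frac{\log(x/x^*)}{(x^*)^k}\longrightarrow g(t_0,0)\,z,\qquad\frac{t-t^*}{(x^*)^a(y^*)^b}\longrightarrow\frac{e^{bz}-1}{b\mu}.$$
For large~$n$ there is thus a value of~$z$ near $2\pi i/b$ at which $t=t^*$ but $x\neq x^*$. This contradicts Lemma~\ref{leaves}.

Hence $\lambda/\mu<0$. Near~$p$ we have $d\log|x|/dv\geq\kappa$ for some $\kappa\in(0,1)$. Stop at the first time~$v_n$ at which $|x|=\delta$ or $|t-t_0|=\delta$. It is finite, and tends to infinity with~$n$. For $v\leq v_n$ we have $|x|\leq\delta e^{-\kappa(v_n-v)}$ and $|y|=\delta e^{-v}$, so $t$ changes by $O(v_ne^{-\kappa v_n})$. The end points therefore accumulate at a point of~$S_0$ with $|x|=\delta$ and $y=0$. By Lemma~\ref{limitset}, the branch $\{y=0\}$ lies in~$\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{structure}]
By Lemmas~\ref{limitset} and~\ref{local}, all of~$Y_0$ lies in~$\Lambda$, and (1) holds. The restriction of~$Z$ to a component~$E$ is a section of $T_E\otimes\mathcal{O}(Y)$ with simple zeros at the singular points. If $N_E$ is their number, (\ref{indices}) gives
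\begin{equation}\label{degree}Y\cdot E=N_E-\chi(E)=\sum_{p\text{ singular}}\theta(E,p).\end{equation}

Call $E$ \emph{spherical} if it has a point where $\theta=-1/n<0$, and \emph{Euclidean} otherwise. The terms $1-\theta$ in~(\ref{indices}) are either zero or at least~$1/2$. Hence a spherical curve is rational and has a unique point with $\theta<0$. If $n=1$, then $\theta=1$ at all its other points. If $n\geq2$, the same is true except at one point, where $\theta=1/n$. We call $n$ the \emph{order} of~$E$. These curves are the rational orbifolds of~\cite{guillot-rebelo}, and the next three steps adapt the analysis of \cite[\S3]{guillot-kato}.

\smallskip\noindent\emph{The orientation.} At a corner, let $\nu=a\lambda+b\mu$. The values of~$\theta$ on the two branches are $\nu/\mu$ and~$\nu/\lambda$. If $\nu=0$, both vanish, both curves are Euclidean, and $\CS(\{x=0\},p)=-b/a$. Otherwise they have opposite signs. Say that $\theta=1/k>0$ on the curve~$E$, of multiplicity~$a$, and $\theta=-1/n$ on the curve~$E'$, of multiplicity~$b$. We call $E'$ a \emph{child} of~$E$. Table~\ref{table} gives
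\begin{equation}\label{reciprocity}bk-an=1,\qquad\CS(E,p)=-\frac nk,\qquad\CS(E',p)=-\frac kn.\end{equation}
In particular $b/n>a/k$. If $E$ is itself spherical, $k$ is either~$1$ or the order of~$E$. So the quotient of the multiplicity by the order increases strictly from a spherical curve to its children, and no curve is its own descendant.

If the point with $\theta<0$ of a spherical curve of order~$n$ and multiplicity~$b$ is free, its Camacho--Sad index is $-k/n$ with $k=1/b$. In this way every spherical curve has a number $k>0$ attached to it. Its singular points with $\theta>0$ are corners with its children, by Lemma~\ref{local}. All its Camacho--Sad indices at singular points are negative, and so is its self-intersection.

\smallskip\noindent\emph{No spherical curve has self-intersection~$-1$.} Let $E$ be such a curve, of order~$n$. A child attached at a point with $\theta=1$ would contribute at most~$-1$ to~$E^2$, in addition to~$-k/n$. So there is none, and $E$ has one singular point if $n=1$ and two if $n\geq2$. Contract~$E$ to a point~$\bar p$ by $\pi:S\to\bar S$, and let $\bar Y$ and~$\bar Z$ be the objects corresponding to $Y$ and~$Z$ on~$\bar S$. The curve~$E$ has at most two neighbors in~$Y$. If it has two, they are distinct, since $E$ is not its own descendant. So $\bar Y$ has simple normal crossings, and its branches at~$\bar p$ are invariant. The lift of~$\bar Z$ is regular along~$E$ when $\bar p$ is singular, and has a pole along~$E$ when $\bar p$ is a regular point of~$\bar Y$.

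If $n=1$, (\ref{degree}) gives $Y=\pi^*\bar Y+E$. The lift of~$\bar Z$ has a pole, so $\bar p$ is regular. If $n\geq2$, (\ref{degree}) gives $Y=\pi^*\bar Y$. Then $Z$ is the lift of~$\bar Z$, and $\bar p$ is singular. As $Z|_E$ has two zeros, the eigenvalues $\lambda,\mu$ at~$\bar p$ are distinct, and the indices on~$E$ are $\lambda/(\mu-\lambda)$ and $\mu/(\lambda-\mu)$. Both are negative, so $\lambda/\mu<0$. In both cases $\bar S$ is reduced, which contradicts the minimality of~$S$.

\smallskip\noindent\emph{Every spherical curve has $k>n$.} We may assume this for its children. Then none of them is attached at a point with $\theta=1$. If $n\geq2$, there is exactly one child, of order $n'<n$. If $n=1$, there is none, and we put $n'=0$. By~(\ref{indices}) and~(\ref{reciprocity}),
$$2\leq-E^2=\frac{k+n'}{n},$$
and thus $k>n$. In particular $k>1$, so the point with $\theta<0$ is a corner. It follows that the spherical curves form chains as in~(3), each attached to a Euclidean curve. It also follows that $\theta=\CS=0$ at every free singular point.

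\smallskip\noindent\emph{The divisor~$P$.} Define $P=\sum c_EE$ by setting $c_E=a_E$ on the Euclidean curves and, along each chain, $c_{E'}=c_E\,n/k$, in the notation of~(\ref{reciprocity}). Since $b/n>a/k$, we have $0<c_E<a_E$ on the spherical curves. This gives~(3). At every corner~$p$, with branches $E$ and~$E'$,
$$c_E\,\CS(E,p)+c_{E'}=0,\qquad c_E\,\theta(E,p)+c_{E'}\,\theta(E',p)=0.$$
The first relation and~(\ref{indices}) give $P\cdot E=0$. Let $v_E$ and~$f_E$ be the numbers of corners and of free singular points on~$E$. Summing $P\cdot E=0$ over~$E$ gives $\sum c_EE^2=-\sum c_Ev_E$. By adjunction and~(\ref{indices}),
$$K_S\cdot P=\sum_Ec_E\big(v_E-\chi(E)\big)=\sum_Ec_E\Big(\sum_{p\text{ corner}}\theta(E,p)-f_E\Big)=-\sum_Ec_Ef_E,$$
the terms coming from the corners canceling in pairs. This proves~(2).
\end{proof}

\begin{rema}
For curves of zeros of a vector field, the first relation in~(\ref{reciprocity}) holds with the opposite sign. Spherical curves can then close up into a cycle, and this is how Kato surfaces arise in~\cite{guillot-kato}. For curves of poles, the sign forbids it.
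\end{rema}

\begin{exem}\label{ex-painleve}
For the first Painlev\'e equation $w''=6w^2+t$, on Okamoto's surface, $Y$ is a reduced divisor whose dual graph is the affine diagram~$\tilde E_8$ (see~\cite{STT}). It satisfies the conclusions of Proposition~\ref{structure}. The central curve is Euclidean, with $\theta=1/2$, $1/3$ and~$1/6$ at its corners, and $6P$ is the anticanonical divisor. No multiple of~$P$ moves. The next section deals with such divisors.
\end{exem}

\section{Divisors of poles without a fibration}\label{sec-rigid}

Let $Y_0$ and~$P$ satisfy the conclusions of Proposition~\ref{structure}. The divisor~$P$ is nef, and $P^2=0$. A curve is orthogonal to~$P$ if and only if it is contained in~$Y_0$ or disjoint from it. In particular, every component of~$Y$ is orthogonal to~$P$. We say that $Y_0$ is \emph{rigid} if every element of~$\LL$ whose divisor of poles is orthogonal to~$P$ belongs to~$\kk$.

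\begin{prop}\label{inaccessible}
If $Y_0$ is rigid, it does not meet~$\Lambda$.
\end{prop}

We will construct a function that tends to infinity at~$Y_0$ and has a bounded derivative along~$X$. For the equations of Painlev\'e, functions with this role are built from explicit modifications of the Hamiltonian (see \cite{shimomura}, \cite{duistermaat-joshi}). Here we obtain local Hamiltonians from a two-form, as is done for those equations in~\cite{STT}. Differential forms and their differentials are taken relative to~$\kk$, that is, along the fibers of~$M$. The derivation~$X$ acts on them by $\mathcal{L}_X(f\,dg)=(Xf)\,dg+f\,d(Xg)$.

\begin{lemma}\label{twoform}
If $Y_0$ is rigid, it has no free singular points, and there is a non-zero rational two-form~$\omega$ on~$S$ such that:
\begin{enumerate}
\item $\mathcal{L}_X\omega=c\,\omega$, with $c\in\kk$;
\item near~$Y_0$, the divisor of~$\omega$ is $-\sum_{E\subset Y_0}(m_E+1)E$, with all $m_E\geq0$.
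\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be a positive integral multiple of~$P$. By rigidity, $h^0(jD)=1$ for all $j\geq1$. For large~$j$ we have $h^2(jD)=0$, and Riemann--Roch gives
$$1\geq\chi(\mathcal{O}_S)-\tfrac j2K_S\cdot D.$$
So $K_S\cdot P\geq0$. By Proposition~\ref{structure}, $K_S\cdot P=0$ and there are no free singular points.

We first find a two-form~$\omega$ whose poles lie in~$Y$, and which has a pole along some component of~$Y_0$. Suppose that $h^1(\mathcal{O}_S)=0$. By Riemann--Roch, $h^0(K_S+D)\geq1+h^0(K_S)$. The members of $|K_S+D|$ are orthogonal to~$P$, so rigidity gives $h^0(K_S+D)\leq1$. Hence $h^0(K_S)=0$, and a non-zero section of $K_S+D$ is the required form.

Suppose that $h^1(\mathcal{O}_S)>0$. The Albanese map cannot contract~$Y_0$, for hyperplane sections of its image would then contradict rigidity. So there is a regular one-form~$\zeta$ that does not vanish identically on some component $E=\{x=0\}$ of~$Y_0$. Put $\omega=\zeta\wedge\mathcal{L}_X\zeta$, whose poles lie in~$Y$. Near a generic point of~$E$, write $\zeta=dz$, so that $(t,x,z)$ are analytic coordinates. Since $E$ is invariant, $Xz$ has a pole of order~$a_E$ along~$E$. Thus $\omega=dz\wedge d(Xz)$ has a pole along~$E$.

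In both cases, the poles of~$\omega$ are orthogonal to~$P$. So are its zeros, because $K_S\cdot P=0$. The poles of the function $c=\mathcal{L}_X\omega/\omega$ lie in~$Y$ or in the divisor of~$\omega$, so $c\in\kk$ by rigidity. Near~$Y_0$, the divisor of~$\omega$ has the form in~(2), for some integers~$m_E$, at least one of which is non-negative.

Let $R=\sum m_EE$. By adjunction,
\begin{equation}\label{adjunction}R\cdot E=\chi(E)-v_E\end{equation}
for $E\subset Y_0$, where $v_E$ is the number of corners on~$E$. Since $N_E=v_E$, (\ref{degree}) gives $(R+Y_0)\cdot E=0$. By Zariski's lemma, $R+Y_0=\gamma P$ for some rational number~$\gamma$. As $P\leq Y_0$ and some $m_E$ is non-negative, $\gamma\geq1$. So $m_E=(\gamma-1)a_E\geq0$ outside the chains.

Let $E_1,\ldots,E_r$ be a chain, attached to~$E_0$. Put $m_i=m_{E_i}$ and $m_{r+1}=-1$. Then (\ref{adjunction}) reads
$$m_{i-1}+m_{i+1}=-E_i^2\,m_i,\qquad1\leq i\leq r.$$
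Suppose that one of $m_1,\ldots,m_r$ is negative, and let $i$ be the first index at which their minimum is attained. Since $m_0\geq0$ and $m_i\leq-1$, we have $m_{i-1}>m_i$ and $m_{i+1}\geq m_i$. The left-hand side is then greater than~$2m_i$, and the right-hand side is at most~$2m_i$. This contradiction proves~(2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{inaccessible}]
We work in~$M$, near $Y_0\cap S_0$. Let $\mathcal{A}^j$ be the sheaf of relative $j$-forms with logarithmic poles along~$Y_0$. At $p\in Y_0\cap S_0$, take coordinates $(t,x,y)$ in which the support of~$Y_0$ is $\{x=0\}$ or $\{xy=0\}$. Let $s$ and~$e$ be the monomials that define $Y_0$ and $R=\sum m_EE$. Then $e\omega$ generates~$\mathcal{A}^2$.

Write $X=\partial_t+V$. Since there are no free singular points, $sV$ is a nowhere vanishing logarithmic vector field. Hence the form $\eta=i_V\omega$ is $(es)^{-1}$ times a nowhere vanishing section of~$\mathcal{A}^1$. By Lemma~\ref{twoform},
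$$d\eta=c\,\omega-\partial_t\omega\in e^{-1}\mathcal{A}^2.$$

Expand $\eta$ in terms
$$x^iy^j\Big(A(t)\frac{dx}{x}+A'(t)\frac{dy}{y}\Big)\qquad\text{or}\qquad x^i\Big(A(t,y)\frac{dx}{x}+A'(t,y)\,dy\Big),$$
according to whether $p$ is a corner or not. Let $\eta_0$ be the sum of the terms that lie in $e^{-1}\mathcal{A}^1$. The operator~$d$ preserves the exponents, so each of the other terms is closed. Since $m_E\geq0$, each of them also has a negative exponent. If $i<0$, its primitive is $x^iy^jA/i$ or $x^iA/i$, and if $j<0$, it is $x^iy^jA'/j$. Summing these primitives, we get
$$\eta=dH+\eta_0,\qquad\eta_0\in e^{-1}\mathcal{A}^1,$$
with $esH$ holomorphic. The term with monomial $(es)^{-1}$ is one of those that were integrated, and it shows that $esH$ does not vanish at~$p$. (At a point that is not a corner, this is because $Zy\neq0$.) After shrinking the chart, $esH$ is a unit.

These functions have two properties. First, $\eta(V)=0$, so
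$$XH=\partial_tH-\eta_0(V)\in(es)^{-1}\mathcal{O},$$
and \emph{$XH/H$ is holomorphic}. Second, let $H'$ be the function of another chart. The vector fields~$\partial_t$ of the two charts differ by a holomorphic logarithmic one, tangent to the fibers. Thus $d(H-H')\in e^{-1}\mathcal{A}^1$. Since $m_E\geq0$, this gives $H-H'\in e^{-1}\mathcal{O}$, and \emph{$H/H'-1$ is divisible by~$s$}.

Cover $Y_0\cap S_0$ by finitely many such charts, with functions~$H_i$. Let $(\rho_i)$ be a smooth partition of unity subordinate to them on a neighborhood of $Y_0\cap S_0$, and set
$$W=\sum_i\rho_i\log|H_i|.$$
This function is smooth off~$Y_0$ and tends to~$+\infty$ at~$Y_0$. In the $j$-th chart,
$$XW=\frac12\sum_i\rho_i\frac{XH_i}{H_i}+\sum_i(X\rho_i)\log\Big|\frac{H_i}{H_j}\Big|.$$
The first sum is bounded. In the second, $X\rho_i=O(|s|^{-1})$ and $\log|H_i/H_j|=O(|s|)$. Hence $|XW|\leq C$ on a compact neighborhood~$\mathcal{N}$ of $Y_0\cap S_0$ that meets no other component of~$Y$.

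Suppose that points $\phi(t_n)\notin Y$ converge to a point of $Y_0\cap S_0$. Then $W(\phi(t_n))\to\infty$. Follow the integral curve of~$X$ through~$\phi(t_n)$ over the segment $[t_n,t_0]$. While it stays in~$\mathcal{N}$, the function~$W$ varies by at most $2C|t_n-t_0|$. Over a small disk around~$t_0$, $W$ is bounded on~$\partial\mathcal{N}$. So, for large~$n$, the curve remains in a compact subset of $\mathcal{N}\setminus Y$, where $X$ is holomorphic. It is then defined up to~$t_0$, and $t_0\in\Omega$. This is a contradiction.
\end{proof}

\section{Movable singularities of single-valued solutions}\label{sec-movable}

We first prove Theorems~B and~C in their geometric form.

\begin{theorem}\label{main}
Let $S$ be a minimal model of $(\LL,X)$. There is a countable subset of~$B$ such that the following holds for every $t_0$ outside it. If a single-valued solution $\phi:\Omega\to M$ has $t_0\in\partial\Omega$, then $\Omega$ contains a punctured neighborhood of~$t_0$, and there is a fibration $f:S\to C$ onto a curve such that $X$ preserves the subfield $\kk(C)$ of~$\LL$.
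\end{theorem}

\begin{proof}
Consider the finitely many connected components~$Y_0$ of~$Y$ that satisfy the conclusions of Proposition~\ref{structure}. These conclusions concern~$S$, and do not involve $\phi$ or~$t_0$. For each rigid one, fix a form as in Lemma~\ref{twoform}.

For each of the others, fix a non-constant function whose divisor of poles is orthogonal to~$P$. This divisor is nef. By the Hodge index theorem, it is numerically proportional to~$P$ and has vanishing self-intersection. The function is thus a morphism, and we let $f:S\to C$ be its Stein factorization. By Zariski's lemma, the support of~$Y_0$ is that of a whole fiber. All the components of~$Y$ lie in fibers, being orthogonal to~$P$. For $g\in\kk(C)$, the function~$Xg$ therefore has no poles on a general fiber, and belongs to~$\kk(C)$. So $X$ induces a derivation~$X_C$ of~$\kk(C)$.

Let $t_0$ be general with respect to all these objects, and let $\phi$ be as in the statement. By Lemma~\ref{limitset} and Propositions~\ref{structure} and~\ref{inaccessible}, $\Lambda$ meets a component~$Y_0$ that is not rigid. This gives the fibration.

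Over~$\Delta$, the curve~$C$ becomes a family of curves~$\mathcal{C}$, and $f(Y_0)$ becomes a section $\{x=0\}$ of it. Let $q$ be the point of this section over~$t_0$. Near~$q$, either $X_C$ is holomorphic, or it is $\partial_t+x^{-j}g\,\partial_x$ with $j\geq1$ and $g$ a unit. In both cases it defines a regular foliation near~$q$, and $t$ is not constant on the leaf through~$q$. Take a flow box around~$q$ over which $X$ has no poles other than~$Y_0$. There is a disk $\Delta'\ni t_0$ contained in the image under~$t$ of every plaque close enough to~$q$.

Choose $t_1\in\Omega$ with $\phi(t_1)\notin Y$ and $f(\phi(t_1))$ close to~$q$, and let $\Pi$ be the plaque through this point. It is not contained in $\{x=0\}$. Let $\Pi^*$ be the complement in~$\Pi$ of its finitely many points on $\{x=0\}$; it is connected, and $X_C$ is holomorphic along it. The preimage under~$f$ of a path in~$\Pi^*$ is a compact set on which $X$ is holomorphic. So the path lifts to an integral curve of~$X$ starting at~$\phi(t_1)$. By Lemma~\ref{leaves}, $t(\Pi^*)\subset\Omega$. Hence $\Omega$ contains all but finitely many points of~$\Delta'$.
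\end{proof}

\begin{proof}[Proof of Theorems~B and~C]
Consider first an equation $G(t,w,w')=0$, with $G\neq0$. By Painlev\'e's theorem (\cite{painleve}, see also~\cite{hille}), there is a closed discrete subset of~$B$ such that a solution continued along a segment has at worst an algebraic singularity at its end point, unless this point belongs to the subset. A single-valued solution has no algebraic branch points. Its singular points that can be reached from~$\Omega$ by a segment therefore belong to the subset. These are dense among its singular points, so all of them do.

Now factor $F$ into irreducible polynomials over~$\kk$. For each factor~$F_i$ that involves~$w''$, choose a minimal model~$S_i$. Choose also a polynomial~$R_i$, not divisible by~$F_i$, such that $\{F_i=0,\ R_i\neq0\}$ is identified with an open subset of~$S_i$ disjoint from the poles of~$X$. Eliminating~$w''$ between $F_i$ and~$R_i$ gives a non-trivial equation of order at most one. Multiply these equations, the factors of~$F$ that do not involve~$w''$, and their conjugates. We obtain a single non-trivial equation $G(t,w,w')=0$ with coefficients meromorphic in~$B$. Let $\Theta$ be the union of the discrete set attached to~$G$ and of the countable sets given by Theorem~\ref{main} for the~$S_i$.

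Let $w$ be single-valued in~$B$ and let $t_0\notin\Theta$ be a singular point. Let $\Delta$ be a small disk around~$t_0$. On each component of $\Omega\cap\Delta$, either $G$ vanishes, or there is an~$i$ such that $F_i$ vanishes and $R_i$ does not vanish identically. Group the components according to these finitely many possibilities. On each group, $w$ is single-valued in~$\Delta$, and $t_0$ is a boundary point of at least one group. By the first paragraph, it is not the group where $G$ vanishes.

On the group~$\Omega_i$ in question, $(w,w',w'')$ defines a meromorphic, hence holomorphic, section~$\phi$ of the projective family given by~$S_i$. It is a solution in the sense of~\S\ref{ss-solutions}. It is single-valued, because $w$ is a rational function on~$S_i$ and any continuation of~$\phi$ gives one of~$w$. By Theorem~\ref{main}, $t_0$ is isolated. If $F$ is irreducible, any $u\in\kk(C)\setminus\kk$ is algebraically dependent with~$Xu$ over~$\kk$, and this proves Theorem~C.

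Finally, $B\cap\partial\Omega$ consists of points of~$\Theta$ and of isolated points, so it is countable. Its complement in~$B$ is then connected, and must be equal to~$\Omega$. This proves Theorem~B.
\end{proof}

\section{Natural boundaries}\label{sec-boundaries}

\begin{proof}[Proof of Theorem~A]
The set of points of the arc across which $w$ extends is open. If it is not dense, there is a smaller disk~$B'$, centered on the arc, such that $w$ extends across no point of $B'\cap\partial\mathbf{D}$. A continuation of~$w$ along a path in~$B'$ that leaves~$\mathbf{D}$ would extend~$w$ across the first point where the path meets the circle. So the restriction of~$w$ to $B'\cap\mathbf{D}$ is single-valued in~$B'$. By Theorem~B, $B'\setminus\mathbf{D}$ is countable, which is absurd.
\end{proof}

Read in the other direction, Theorem~A is a criterion for algebraic independence.

\begin{coro}
Let $w$ be meromorphic on~$\mathbf{D}$, and suppose that an open arc of~$\partial\mathbf{D}$ is a natural boundary for~$w$. Then $w$, $w'$ and~$w''$ are algebraically independent over the field of germs of meromorphic functions at any point of this arc.
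\end{coro}

For automorphic functions, a result of this kind is due to Mahler~\cite{mahler}, whose proof uses their invariance under a group. The corollary needs no such symmetry. It applies, for example, to every power series of finite positive radius of convergence that satisfies Fabry's gap condition.

By the theorem of P\'olya and Carlson~\cite{carlson}, a power series with integer coefficients and radius of convergence~$1$ either is rational or has the unit circle as a natural boundary. We deduce:

\begin{coro}
A power series with integer coefficients and radius of convergence~$1$ that satisfies an algebraic differential equation of order at most two over~$\mathbf{C}(t)$ is a rational function.
\end{coro}

Jacobi's series shows that the order cannot be raised to three in these corollaries or in Theorem~A. The automorphic functions of Schottky groups, whose singular sets are Cantor sets, show the same for Theorem~B.

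\end{document}
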